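\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\noise}{\mathrm{noise}}
\newcommand{\blind}{\mathrm{blind}}
\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\cF}{\mathcal{F}}
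\newcommand{\cN}{\mathcal{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\tail}{\overline{\Phi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Sample Exponent of Agnostic Learning\\ under Gaussian Marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many samples a polynomial-time algorithm needs to agnostically learn a low-dimensional concept class under the Gaussian distribution on $\R^d$. For fixed accuracy the answer is a power of $d$, and earlier work located the exponent only up to a constant factor.

We determine the exponent. For each $k\ge2$ we give an algorithm that uses $\widetilde O(d^{k/2})$ samples and matches the error guarantee of degree-$k$ polynomial regression, which fits $\Theta(d^k)$ coefficients. The same algorithm is optimal for every low-dimensional class of bounded surface area and at every noise rate: statistical query and low-degree lower bounds show that a smaller error requires $d^{(k+1)/2-o(1)}$ samples.

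For halfspaces we obtain explicit constants and proper learners. The exponent for error $\OPT+\eps$ is $(\pi/32+o(1))/\eps^2$, and for approximation factor $1+\mu$ it is $(\pi/8+o(1))/\mu^2$. With $\widetilde O(d/\eps^2)$ samples and fully polynomial time we output a halfspace of error $2.0917\ldots\cdot\OPT+\eps$. The exponent needed to improve this factor is exactly $3/2$.
\end{abstract}

\section{Introduction}

This paper concerns the number of samples needed to learn a low-dimensional concept efficiently when the data are Gaussian and the labels are arbitrary. The setting is as follows.

\begin{definition}[Agnostic learning of $K$-dimensional concepts]
Let $\cF$ be a nonempty family of measurable functions $f:\R^K\to\{\pm1\}$. Its \emph{concepts} on $\R^d$ are the maps $x\mapsto f(Ux)$, where $f\in\cF$ and $U\in\R^{K\times d}$ has orthonormal rows. A learner receives i.i.d.\ examples from a distribution $D$ on $\R^d\times\{\pm1\}$ with $x\sim\cN(0,I_d)$. It outputs a hypothesis $h$, whose error $\err(h):=\Pr[h(x)\ne y]$ is compared with the infimum $\OPT$ of the errors of all concepts. The learner is \emph{proper} if $h$ is a concept.
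\end{definition}

Halfspaces, intersections of $K$ halfspaces and Boolean functions of $K$ halfspaces are all of this form. For these classes $O(d)$ samples suffice at fixed accuracy if time is unlimited. The standard efficient method is $L_1$ polynomial regression \cite{KKMS08,KOS08}. At degree $k$ it reaches error $\OPT+E_k/2+\eps$, where
\[
E_k:=\sup_{f\in\cF}E_k(f),\qquad E_k(f):=\min_{\deg p\le k}\ \E_{z\sim\cN(0,I_K)}|f(z)-p(z)|.
\]
Diakonikolas, Kane, Pittas and Zarifis \cite{DKPZ21} asked whether this method can be beaten. They proved that statistical query algorithms can gain at most a constant factor in the exponent of $d$. This leaves the exponent itself open. It also leaves open the best error for a given sample budget. For example, the constant-factor learners for halfspaces \cite{ABL17,DKS18,DKTZ22} come with an unspecified constant.

We answer both questions. Table~\ref{tab} summarizes the results.

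\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Concept class}&\textbf{Error}&\textbf{This Work}&\textbf{Prior Best}\\
\midrule
$K$-dimensional&$\OPT+E_k/2+\eps$&$\widetilde O(d^{k/2})$, $k\ge2$&$\widetilde O(d^k)$ \cite{KKMS08}\\
Halfspaces&$\OPT+\eps$&$d^{(\pi/32+o(1))/\eps^2}$&$d^{O(1/\eps^2)}$ \cite{DKN10,TV26}\\
Halfspaces&$(1+\mu)\OPT+\eps$&$d^{(\pi/8+o(1))/\mu^2}$&$d^{O(1/\mu^2)}$ \cite{DIKM26}\\
Halfspaces&$\alpha\,\OPT+\eps$&$\alpha=2.0917\ldots$, $\widetilde O(d/\eps^2)$&$\alpha=O(1)$ \cite{DKS18,DKTZ22}\\
\bottomrule
\end{tabular}
\caption{Sample sizes of polynomial-time learners. The first three rows omit factors that do not depend on $d$. Our halfspace learners are proper.}
\label{tab}
\end{table}

\paragraph{Comparison to computational hardness results.}
Our algorithms are matched by lower bounds in the two usual restricted models. A \emph{statistical query} (SQ) of tolerance $\tau$ returns the mean of a chosen function $\R^d\times\{\pm1\}\to[-1,1]$ up to error $\tau$, and corresponds to about $\tau^{-2}$ samples. \emph{Low-degree tests} are the standard model for spectral methods \cite{KWB19}.

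\begin{definition}[Hardness below an exponent]\label{def:hard}
A learning guarantee is \emph{hard below exponent $a$} if for every $\kappa\in(0,1)$ there is $\kappa'>0$ such that the following hold for all large $d$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item An SQ algorithm with tolerance $d^{-(a-\kappa)/2}$ that meets the guarantee with probability $2/3$ makes at least $2^{d^{\kappa'}}$ queries.
\item Any algorithm that meets the guarantee solves a testing problem, null against planted, on which low-degree tests fail. That is, if $n\le d^{a-\kappa}$ and a statistic $S$ of $n$ examples is a sum of functions of at most $d^{\kappa'}$ examples each, then
$|\E_{\rm planted}S-\E_{\rm null}S|\le o(1)\sqrt{\Var_{\rm null}S}$.
\end{enumerate}
The guarantee has \emph{sample exponent $a$} if it is hard below $a$ and a polynomial-time algorithm meets it with $d^{a+o(1)}$ samples.
\end{definition}

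\subsection{Our Contributions}

Call a $\pm1$-valued function $f$ \emph{$\Gamma$-regular} if $\Pr[f(z)\neq f(z')]\le\Gamma\sqrt{1-\rho}$ for $\rho$-correlated standard Gaussians $z,z'$ and all $\rho\in[0,1]$. Boolean functions of $K$ halfspaces are $K$-regular, and a bound on Gaussian surface area implies regularity \cite[Corollary~14]{KOS08}. The optimal error turns out to be the value of a moment problem that does not involve $d$.

\begin{definition}[Flat instances]\label{def:flat}
A function $g$ from Gaussian space to $[-1,1]$ is \emph{$k$-flat} if $\E[gp]=\E[g]\E[p]$ for all polynomials $p$ of degree at most $k$. A \emph{$k$-flat instance} is a pair $(F,g)$ of functions of $(s,z)\in\R^K\times\R^K$ such that
\begin{itemize}[itemsep=0pt]
\item $F(s,z)=f(As+Bz)$, where $f\in\cF$ and $AA^\top+BB^\top=I_K$;
\item $g(s,\cdot)$ is $k$-flat for every $s$.
\end{itemize}
For independent standard Gaussians $s,z$, put
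\[
\noise(F,g):=\frac{1-\E[Fg]}2,\qquad \blind(g):=\frac{1-\E_s|\E_zg(s,z)|}{2},
\]
and let $\Psi_k(\beta)$ be the supremum of $\blind(g)$ over $k$-flat instances with $\noise(F,g)\le\beta$.
\end{definition}

One should read $g$ as the conditional mean of the label. Then $\noise(F,g)$ is the error of the concept $F$, and $\blind(g)$ is the least error of a predictor that sees $s$ but not $z$.

\begin{theorem}[Optimal error at every sample exponent]\label{thm:main}
Fix $K,k\ge1$, $\Gamma\ge1$ and $\eps\in(0,1/10)$, and let every member of $\cF$ be $\Gamma$-regular.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item There is an algorithm, depending only on $K,k,\Gamma,\eps$, that draws $C\,d^{\max\{1,k/2\}}(\log 2d)^{C_k}$ samples, runs in time $C\,d^{O(k)}$, and with probability at least $0.9$ outputs $h$ with
\[
\err(h)\le\Psi_k(\OPT+\eps)+\eps .
\]
Here $C$ depends only on $K,k,\Gamma,\eps$, and $C_k$ only on $k$.
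\item For every $\beta\ge0$, reaching error $\Psi_k(\beta)-\eps$ on all $D$ with $\OPT\le\beta$ is hard below exponent $(k+1)/2$.
\end{enumerate}
\end{theorem}

The classes listed above are \emph{affinely closed}: if $f\in\cF$, then $z\mapsto f(Bz+a)$ is in $\cF$ for every $K\times K$ matrix $B$ and every $a\in\R^K$. For such classes the worst-case excess error is exactly that of polynomial regression.

\begin{corollary}[The square root of polynomial regression]\label{cor:sqrt}
Suppose also that $\cF$ is affinely closed. Then the algorithm of Theorem~\ref{thm:main} has error at most $\OPT+E_k/2+2\eps$, and error $\OPT+E_k/2-\eps$ is hard below exponent $(k+1)/2$. In particular, if $k\ge2$ and $E_k<2\eps<E_{k-1}$, then error $\OPT+\eps$ has sample exponent exactly $k/2$.
\end{corollary}

For halfspaces we compute the exponents asymptotically. Requiring a proper output does not change their leading constants.

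\begin{theorem}[Sample exponents for halfspaces]\label{thm:half}
There are proper learners for halfspaces, running in time polynomial in $d$ for fixed accuracy parameters, that reach
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item error $\OPT+\eps$ from $O_\eps\big(d^{(\pi/32+o(1))/\eps^2}\big)$ samples, where $o(1)$ refers to $\eps\to0$;
\item error $(1+\mu)\OPT+\eps$ from $O_{\mu,\eps}\big(d^{(\pi/8+o(1))/\mu^2}\big)$ samples, where $o(1)$ refers to $\mu\to0$.
\end{enumerate}
Even for improper learners, (a) is hard below exponent $(\pi/32-o(1))/\eps^2$, and (b) with $\eps\le\mu^2$ is hard below exponent $(\pi/8-o(1))/\mu^2$.
\end{theorem}

At a linear sample size the optimal factor has a closed form. With $\Phi$ the Gaussian distribution function, let
\[
\alpha_\star:=\frac1{4\big(1-\Phi(\sqrt{2\ln2})\big)}=2.0917\ldots
\]

\begin{theorem}[The optimal factor with linearly many samples]\label{thm:linear}
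For $\eps,\delta\in(0,1/10)$ there is an algorithm that draws $n=O\big((d\log(1/\eps)+\log(1/\delta))/\eps^2\big)$ samples, runs in time $O(n(d+\log n)/\eps^4)$, and with probability $1-\delta$ outputs a halfspace of error at most $\alpha_\star\OPT+\eps$.

For every $\alpha<\alpha_\star$ and every small enough fixed $\eps$, error $\alpha\,\OPT+\eps$ is hard below exponent $3/2$. For some $\alpha<\alpha_\star$ and every fixed $\eps$, this error is reached in polynomial time from $\widetilde O(d^{3/2})$ samples.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:half} are statements about fixed accuracy and growing $d$. Their constant factors are very large, and their run-time is still $d^{O(k)}$. Only the first algorithm in Theorem~\ref{thm:linear} is polynomial in $1/\eps$. Our algorithms work with samples, and we do not claim that they can be simulated by statistical queries at the corresponding tolerance.

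\subsection{Algorithm overview}

We grow a subspace $V$ one direction at a time and cut it into small cells. On each cell, let $P$ be the best degree-$k$ polynomial predictor of $y$ in the variables orthogonal to $V$. We never compute $P$, since it has about $d^k$ coefficients. We only estimate its $d\times d$ \emph{influence matrix} $\bM=\E[\nabla P\nabla P^\top]$ in operator norm, and for this about $d^{k/2}$ samples suffice. While $\bM$ has a large eigenvalue, we add the eigenvector to $V$.

Two points need care. First, the new direction need not help to predict $y$. For instance, $y$ may correlate only with the product of that direction and a quadratic form of high rank. We therefore measure progress by the sum of the energies of the best predictors of \emph{all} degrees below $k$. This sum rises by almost the eigenvalue, so the loop ends after a number of rounds independent of $d$.

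Second, the error analysis must not lose a constant factor. When $\bM$ is small, the Gaussian Poincar\'e inequality shows that the labels are almost $k$-flat along any $K$ directions outside $V$. We correct them to be exactly $k$-flat. The result is an instance in the sense of Definition~\ref{def:flat} whose blind error is, up to $O(\eps)$, at least the error of our hypothesis. Every such instance is also a hard instance, so the two bounds meet.

\begin{algorithm}[h]
\caption{Agnostic Learner with $\widetilde O(d^{\max\{1,k/2\}})$ Samples}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input:} $K,k,\Gamma,\eps$ and sample access to $D$
\State Choose $\eta,R,L$ as in \eqref{eq:params} and set $V\gets\{0\}$
\Loop\ (at most $R+1$ times)
\State From fresh samples, compute a symmetric $\widehat\bM$ with $\|\widehat\bM-\bM\|\le\eta/4$
\State If all eigenvalues of $\widehat\bM$ are at most $3\eta/4$, leave the loop
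\State Append a top unit eigenvector of $\widehat\bM$ to the basis of $V$
\EndLoop
\State \Return the classifier that predicts the empirical majority label on each cell of $V$
\end{algorithmic}
\end{algorithm}

\subsection{Related Work}

\paragraph{Dimension reduction.}
The influence matrix of a fitted polynomial was used for proper learning of halfspaces in \cite{DKKTZ21}. Tikhonov and Vasilyan \cite{TV26} made this work at the $L_1$ approximation degree and for functions of $K$ halfspaces. From these papers we take the use of the Poincar\'e inequality to discard directions of low influence, and the extraction of a proper hypothesis from a mixture of halfspaces in $V$. Both papers estimate the whole polynomial.

The closest earlier result is due to Diakonikolas, Iakovidis, Kane and Zarifis \cite{DIKZ25}; see also \cite{DIKR25,DIKM26}. They introduced the scheme of growing $V$ by conditional moments on cells, which we follow. Their algorithm draws on the order of $d^k$ samples, and their characterization loses constant factors both in the exponent and in the noise rate.

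\paragraph{Tensor unfolding.}
Unfolding solves tensor PCA at the square-root scale \cite{MR14}. Damian, Lee and Bruna \cite{DLB25} used an unfolded Hermite tensor, with the diagonal terms removed, to recover the subspace of a \emph{well-specified} multi-index model from $d^{k/2}$ samples. They suggested combining it with the discretization of \cite{DIKZ25}. Our estimator is a two-sample version of theirs, analyzed for arbitrary labels. For a single known link and squared loss, \cite{WZDD24} reach $O(\OPT)+\eps$ with a similar number of samples.

\paragraph{Lower bounds and approximation.}
Our lower bounds use known methods: hidden subspaces \cite{DKS17}, $L_1$ duality \cite{DKPZ21}, and the link between statistical queries and low-degree tests \cite{BBHLS21}. What is new is that an algorithm meets them. This resembles Raghavendra's theorem for constraint satisfaction \cite{Rag08}. The order $1/\eps^2$ of the degree for halfspaces is known \cite{DKN10,Gan08}, and Daniely \cite{Dan15} gave the first scheme with factor $1+\mu$. At threshold zero, the approximation constant that we need belongs to Ganzburg's limit theory \cite{Gan08}. We give a direct proof because we need all thresholds at once.

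\section{Notation}

Unless stated otherwise, expectations and norms $\|\cdot\|_q$ of functions refer to the standard Gaussian measure. We write $\varphi$ for its one-dimensional density and $\tail:=1-\Phi$. For vectors and matrices, $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm. The projection of $x$ onto a subspace $V$ is $x_V$. Run-times count arithmetic operations on reals.

A halfspace is a function $\sign(\ip wx-t)$ with $\|w\|=1$ and $t\in[-\infty,\infty]$, and $f_T(z):=\sign(z-T)$. For $h$ with values in $[-1,1]$ we put $\err(h):=(1-\E[yh(x)])/2$. A nondecreasing function of $\ip wx$ with values in $[-1,1]$ is almost everywhere a mixture of halfspaces with normal $w$, so one of those halfspaces has no larger error. Two halfspaces with the same threshold and normals at angle $\vartheta$ disagree with probability at most $\vartheta/\pi$. Indeed, a full rotation of $x$ in the plane of the normals changes the sign at most twice. In particular, halfspaces are $1$-regular.

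Let $H_j$ be the orthonormal Hermite polynomials, and let $g^{[1,k]}$ be the part of the Hermite expansion of $g$ in degrees $1,\dots,k$. Thus $g$ is $k$-flat exactly when $g^{[1,k]}=0$. The Hermite tensor $h_j(x)$ is the symmetric tensor with $\ip{v^{\otimes j}}{h_j(x)}=H_j(\ip vx)$ for unit $v$. Its $d\times d^{j-1}$ flattening is $Z_j(x)$. We use the following standard facts; see \cite[Chapter~11]{OD14}.

\begin{fact}\label{fact:gauss}
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\E\ip T{h_j(x)}^2\le\|T\|_F^2$ for every tensor $T$. If $T$ is symmetric with flattening $A$ and $p=\ip T{h_j}$, then equality holds and $\E[\nabla p\nabla p^\top]=jAA^\top$.
\item (Poincar\'e) $\Var(p)\le\E\|\nabla p\|^2$ for every polynomial $p$.
\item (Hypercontractivity) If $\deg p\le k$ and $q\ge2$, then $\|p\|_q\le(q-1)^{k/2}\|p\|_2$. By H\"older's inequality it follows that $\|p\|_2\le3^k\|p\|_1$.
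\end{enumerate}
\end{fact}

\section{Agnostic Learning with the Square Root of the Samples}\label{sec:upper}

Cut $\R$ into $L$ intervals of equal Gaussian measure. For a univariate function $u$, let $\widetilde u$ be its Gaussian average over each interval, and set
\[
\gamma_L:=\sup\{\|u-\widetilde u\|_2:\ \deg u\le k,\ \|u\|_2=1\}.
\]
For each fixed $u$ the distance tends to $0$ as $L\to\infty$. The space of such $u$ has finite dimension, so $\gamma_L\to0$. We choose $\eta,R,\rho$, and then $L$, so that
\begin{equation}\label{eq:params}
\eta=\frac{\eps^2}{4K9^k},\quad R=\Big\lceil\frac{4k}\eta\Big\rceil,\quad
4\Gamma\sqrt{1-\rho}=\frac\eps2,\quad
\gamma_L\le\min\Big\{\frac\eta{8k},\ \frac\eps2\sqrt{\frac{1-\rho}{2R}}\Big\}.
\end{equation}

Let $V$ have the orthonormal basis $v_1,\dots,v_r$. The \emph{cell} $c(x)$ of $x$ records which interval contains each $\ip{v_i}x$. There are $L^r$ equally likely cells, and $c(x)$ is independent of $x_{V^\perp}$. Let $Y(x):=\E[y\mid x]$. Let $P_{V,j}$ be the orthogonal projection of $Y$ onto the space of functions that are, on each cell, polynomials of degree at most $j$ in $x_{V^\perp}$. With gradients taken along $V^\perp$, the influence matrix is the operator on $V^\perp$ given by
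\[
\bM:=\E\big[\nabla P_{V,k}\,\nabla P_{V,k}^\top\big].
\]
By Fact~\ref{fact:gauss}(i) and the orthogonality of different degrees,
\begin{equation}\label{eq:M}
\bM=L^r\sum_c\sum_{j=1}^kj\,A_{c,j}A_{c,j}^\top,\qquad
A_{c,j}:=\E\big[y\,\mathbf 1\{c(x)=c\}\,Z_j(x_{V^\perp})\big].
\end{equation}
The terms of this sum can be estimated from far fewer samples than the matrices $A_{c,j}$ themselves.

\begin{proposition}[Estimating an unfolded Gram matrix]\label{prop:gram}
Let $x\sim\cN(0,I_d)$, let $\omega\in[-1,1]$ depend on $x$ in any way, and put $A:=\E[\omega Z_j(x)]$. Let $\widehat A_1,\widehat A_2$ be the averages of $\omega Z_j(x)$ over two independent samples of size $n\ge d$. Then
\[
\E\big\|\widehat A_1\widehat A_2^\top-AA^\top\big\|^2\le C_j(\log 2n)^{C_j}\Big(\frac dn+\frac{d^j}{n^2}\Big),
\]
where $C_j$ depends only on $j$.
\end{proposition}

We prove this in Appendix~\ref{app:gram}.

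\subsection{Reducing to a Low-Dimensional Subspace}

We first bound the number of rounds.

\begin{lemma}[Dimension bound]\label{lem:dim}
Let $\Theta(V):=\sum_{j=0}^{k-1}\|P_{V,j}\|_2^2$. If $V'$ is obtained by appending a unit vector $\xi\in V^\perp$ to the basis of $V$, then
\[
\Theta(V')-\Theta(V)\ge\xi^\top\bM\xi-2k\gamma_L .
\]
Consequently, if all its estimates $\widehat\bM$ are accurate, Algorithm~\ref{alg:main} leaves the loop with $\dim V\le R$ and $\|\bM\|\le\eta$.
\end{lemma}

\begin{proof}
Write $x'$ for the projection of $x$ onto $(V')^\perp$. Consider the span of the functions $\mathbf 1\{c(x)=c\}H_a(\ip\xi x)p(x')$, where $c$ is a cell of $V$ and $p$ is a Hermite polynomial of total degree exactly $i$. These spans are orthogonal for different pairs $(a,i)$. Let $w(a,i)$ be the squared norm of the component of $Y$ in the span indexed by $(a,i)$. Then
\[
\|P_{V,j}\|_2^2=\sum_{a+i\le j}w(a,i),\qquad \xi^\top\bM\xi=\sum_{a+i\le k}a\,w(a,i).
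\]
Let $Q_j$ be the sum of the components with $a\le k$ and $i\le j$, so that $\|Q_j\|_2\le\|Y\|_2\le1$. Let $\widetilde Q_j$ be obtained from $Q_j$ by averaging $\ip\xi x$ over its interval. Then $\|\widetilde Q_j\|_2\le\|Q_j\|_2$ and $\|Q_j-\widetilde Q_j\|_2\le\gamma_L$. Moreover, $\widetilde Q_j$ lies in the space onto which $P_{V',j}$ projects. Hence
\[
\|P_{V',j}\|_2^2\ge2\E[Y\widetilde Q_j]-\|\widetilde Q_j\|_2^2\ge\|Q_j\|_2^2-2\gamma_L .
\]
The difference $\|Q_j\|_2^2-\|P_{V,j}\|_2^2$ is the sum of $w(a,i)$ over $a\le k$ and $i\le j<a+i$. A pair with $a+i\le k$ occurs in this sum for exactly $a$ values of $j\in\{0,\dots,k-1\}$. Summing over $j$ proves the inequality.

Every appended vector has $\xi^\top\bM\xi\ge\eta/2$, so it raises $\Theta$ by at least $\eta/4$. Since $0\le\Theta\le k$, at most $R$ vectors are appended. On exit, $\|\bM\|\le3\eta/4+\eta/4$.
\end{proof}

The next lemma turns an almost flat function into a flat one without leaving $[-1,1]$.

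\begin{lemma}[Correction to a flat function]\label{lem:correct}
For every $g$ with values in $[-1,1]$ there is a $k$-flat $g'$ with $\|g-g'\|_\infty\le2\cdot3^k\|g^{[1,k]}\|_2$.
\end{lemma}

\begin{proof}
Put $\lambda:=3^k\|g^{[1,k]}\|_2$. By Fact~\ref{fact:gauss}(iii), the functional $p\mapsto\E[g^{[1,k]}p]$ on polynomials of degree at most $k$ is bounded by $\lambda\|p\|_1$. By the Hahn--Banach theorem it equals $p\mapsto\E[up]$ for some $u$ with $\|u\|_\infty\le\lambda$. Then $u^{[1,k]}=g^{[1,k]}$, and $g':=(g-u)/(1+\lambda)$ has the required properties.
\end{proof}

We can now show that, along any few directions outside $V$, the labels may be replaced by flat ones.

\begin{theorem}[Flat model of the labels]\label{thm:struct}
Suppose $\dim V\le R$ and $\|\bM\|\le\eta$. Let $W\subseteq V^\perp$ have dimension at most $K$. There are $k$-flat functions $g_c:W\to[-1,1]$, one for each cell, such that $G(x):=g_{c(x)}(x_W)$ satisfies:
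\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\E\big|\E[y\mid c(x)]-\E[G\mid c(x)]\big|\le\eps$;
\item $|\E[hy]-\E[hG]|\le2\eps$ for every $\Gamma$-regular $h$ that depends only on $(x_V,x_W)$, and hence for every mixture of such functions.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\bar g_c(z):=\E[y\mid c(x)=c,\ x_W=z]$ and $\bar G(x):=\bar g_{c(x)}(x_W)$. On each cell, $y$ and $P_{V,k}$ have the same correlation with every polynomial of degree at most $k$ in $x_W$. So the part of $\bar g_c$ of degree at most $k$ is $\E[P_{V,k}\mid c(x)=c,\ x_W=z]$. Let $\xi_1,\xi_2,\dots$ be an orthonormal basis of $W$. The Poincar\'e and Jensen inequalities give
\[
\E_c\big\|\bar g_c^{[1,k]}\big\|_2^2\le\sum_i\E\big[(\partial_{\xi_i}P_{V,k})^2\big]=\sum_i\xi_i^\top\bM\xi_i\le K\eta .
\]
Let $g_c$ be the correction of $\bar g_c$ from Lemma~\ref{lem:correct}. Then
\begin{equation}\label{eq:GG}
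\|G-\bar G\|_1\le2\cdot3^k\sqrt{K\eta}=\eps,
\end{equation}
which implies (i).

For (ii), obtain $x'$ from $x$ by resampling $x_V$ within its cell. Then $x'$ is standard Gaussian and $\E\|x-x'\|^2\le2R\gamma_L^2$. The function $\bar h(x):=\E[h(x')\mid x]$ equals $\E[h\mid c(x),x_W]$. Therefore $\E[h\bar G]=\E[\bar h\bar G]=\E[\bar hy]$, and
\[
|\E[hy]-\E[h\bar G]|\le\|h-\bar h\|_1\le\E|h(x)-h(x')|.
\]
Let $h_\rho(x):=\E_zh(\rho x+\sqrt{1-\rho^2}\,z)$. Regularity gives $\|h-h_\rho\|_1\le2\Gamma\sqrt{1-\rho}$. Gaussian integration by parts shows that $h_\rho$ is $(1-\rho)^{-1/2}$-Lipschitz. By \eqref{eq:params},
\[
\E|h(x)-h(x')|\le4\Gamma\sqrt{1-\rho}+\gamma_L\sqrt{2R/(1-\rho)}\le\eps .
\]
Together with \eqref{eq:GG}, this proves (ii).
\end{proof}

\subsection{Prediction in the Reduced Subspace}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
In each round we estimate every term of \eqref{eq:M} by Proposition~\ref{prop:gram}, with $\omega=y\,\mathbf 1\{c(x)=c\}$, and symmetrize the sum. Accuracy $\eta/(4k^2L^{2R})$ for each term is enough. This accuracy and the total number of terms are independent of $d$. By Markov's inequality and a union bound, $C\,d^{\max\{1,k/2\}}(\log2d)^{C_k}$ samples make all estimates accurate with probability $0.95$. The time is $C\,d^{O(k)}$. Lemma~\ref{lem:dim} then shows that the final $V$ satisfies the hypotheses of Theorem~\ref{thm:struct}.

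The least error of a classifier that is constant on cells is
\[
e_V:=\tfrac12\big(1-\E\big|\E[y\mid c(x)]\big|\big).
\]
A further $C$ samples estimate each $\E[y\,\mathbf 1\{c(x)=c\}]$ to within $\eps L^{-R}$ with probability $0.95$. The output then has error at most $e_V+\eps$.

It remains to bound $e_V$. Take a concept $f(Ux)$ of error at most $\OPT+\eps$. Project the row space of $U$ onto $V$ and onto $V^\perp$, and call the images $W_0$ and $W$. Both have dimension at most $K$. Let $s$ and $z$ be the coordinates of $x$ in orthonormal bases of $W_0$ and $W$, padded to length $K$ with independent Gaussians. Then $Ux=As+Bz$ with $AA^\top+BB^\top=I_K$. Put $F(s,z):=f(As+Bz)$. Apply Theorem~\ref{thm:struct} to $W$ and define
\[
g(s,z):=\sum_c\Pr[c(x)=c\mid s]\;g_c(z).
\]
A convex combination of $k$-flat functions is $k$-flat, so $(F,g)$ is a $k$-flat instance. Since $z$ is independent of $x_V$, we have $g=\E[G\mid s,z]$, and so $\E[Fg]=\E[f(Ux)G(x)]$. Part (ii) of Theorem~\ref{thm:struct} gives $\noise(F,g)\le\OPT+2\eps$. By Jensen's inequality and part (i),
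\[
\E_s|\E_zg(s,z)|\le\E\big|\E[G\mid c(x)]\big|\le1-2e_V+\eps .
\]
Thus $e_V\le\blind(g)+\eps/2\le\Psi_k(\OPT+2\eps)+\eps/2$. As $\Psi_k$ is nondecreasing, running the algorithm with $\eps/2$ in place of $\eps$ proves the claim.
\end{proof}

\section{Matching Lower Bounds}\label{sec:lower}

Fix a $k$-flat instance $(F,g)$ and put $m(s):=\E_zg(s,z)$. Write $x=(s,x')\in\R^K\times\R^{d-K}$. For $U\in\R^{K\times(d-K)}$ with orthonormal rows, define distributions $D_U$ and $D_0$ with Gaussian marginals by
\[
D_U:\ \E[y\mid x]=g(s,Ux'),\qquad\quad D_0:\ \E[y\mid x]=m(s).
\]
The map $x\mapsto F(s,Ux')$ is a concept, so $\OPT\le\noise(F,g)$ under $D_U$. Under $D_0$ every hypothesis has error at least $\blind(g)$.

\begin{proposition}[Flat instances are hard]\label{prop:hard}
For every fixed $\eps>0$, reaching error $\blind(g)-\eps$ on all the distributions $D_U$ is hard below exponent $(k+1)/2$.
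\end{proposition}

\begin{proof}
Let $U,U'$ be independent and uniformly random. The density of $D_U$ with respect to $D_0$ is $1+\ell_U$, where $\ell_U=y\,(g(s,Ux')-m(s))/(1+y\,m(s))$. Where $|m(s)|=1$ we have $g=m$ almost surely, and we set $\ell_U=0$. Summing over $y$ gives
\[
\chi(U,U'):=\E_{D_0}[\ell_U\ell_{U'}]=\E_s\,\frac{\mathrm{Cov}_{x'}\big(g(s,Ux'),\,g(s,U'x')\big)}{1-m(s)^2}.
\]
If $T_j$ is the degree-$j$ Hermite tensor of $g(s,\cdot)$, the covariance equals $\sum_{j\ge1}\ip{T_j}{(UU'^\top)^{\otimes j}T_j}$. By flatness $T_1,\dots,T_k$ vanish, and $\sum_{j\ge1}\|T_j\|_F^2\le1-m(s)^2$. Hence $|\chi|\le\|UU'^\top\|^{k+1}$.

Each entry $X$ of $UU'^\top$ is a coordinate of a random unit vector in $\R^{d-K}$. So $\E X^{2p}\le(p/(d-K))^p$ for integers $p\ge1$. It follows that the $L_p$ norm of $\|UU'^\top\|_F^2$ is at most $2K^2p/(d-K)$ for all real $p\ge1$. For $q:=\lfloor d^{\kappa/(k+1)}\rfloor$ we obtain
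\begin{equation}\label{eq:chi}
\|\chi\|_q\le\Big(\frac{K^2(k+1)q}{d-K}\Big)^{(k+1)/2}=O\big(d^{-(k+1)/2+\kappa/2}\big).
\end{equation}

\emph{Statistical queries.} Let $\tau:=d^{-(k+1)/4+\kappa/2}$. Fix a query $\phi$, and let $\mathcal B$ be the set of $U$ with $\E_{D_U}\phi-\E_{D_0}\phi>\tau$. The Cauchy--Schwarz and H\"older inequalities give
\[
\tau\Pr[\mathcal B]\le\E_{D_0}\Big[\phi\cdot\E_U[\mathbf 1_{\mathcal B}(U)\ell_U]\Big]
\le\Big(\E\big[\mathbf 1_{\mathcal B}(U)\mathbf 1_{\mathcal B}(U')\chi\big]\Big)^{1/2}
\le\Pr[\mathcal B]^{1-1/q}\,\|\chi\|_q^{1/2}.
\]
By \eqref{eq:chi}, $\Pr[\mathcal B]\le2^{-q}$ for large $d$. The same holds for $-\phi$.

Now run an algorithm with at most $2^{q/2}$ queries and answer them according to $D_0$. Treat the error of its output as one more query. For a $1-o(1)$ fraction of $U$, all these answers are within $\tau$ of their values under $D_U$. For such $U$ the output has error at least $\blind(g)-\tau>\blind(g)-\eps$. Averaging over the algorithm's coins gives a $U$ on which it succeeds with probability $o(1)$.

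\emph{Low-degree tests.} A learner with the stated guarantee distinguishes $D_0$ from a random $D_U$: it estimates the error of its output on fresh examples. For $n$ examples the likelihood ratio is $\E_U\prod_{i\le n}(1+\ell_U(x_i,y_i))$. Each $\ell_U$ has mean zero under $D_0$. So the projection of this ratio onto sums of functions of at most $q$ examples has squared norm
\[
\sum_{i=0}^q\binom ni\E[\chi^i]\le\exp(n\|\chi\|_q).
\]
By \eqref{eq:chi} this is $1+o(1)$ when $n\le d^{(k+1)/2-\kappa}$. The Cauchy--Schwarz inequality now gives part (ii) of Definition~\ref{def:hard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Take an instance with $\noise(F,g)\le\beta$ and $\blind(g)\ge\Psi_k(\beta)-\eps/2$, and apply Proposition~\ref{prop:hard} with $\eps/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sqrt}]
Take a $k$-flat instance and fix $s$. The function $f:=F(s,\cdot)$ lies in $\cF$. Let $p$ be a best $L_1$ approximation to $f$ of degree at most $k$. Then $|\E p|\le1$. Indeed, $\E p>1$ would give $\|f-p\|_1>1-\E f=\|f-1\|_1$, and the case $\E p<-1$ is symmetric. By flatness,
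\[
\E_z[fg]=\E_z[(f-p)g]+m(s)\E p\le E_k+|m(s)|.
\]
Averaging over $s$ gives $\Psi_k(\beta)\le\beta+E_k/2$, which proves the upper bound.

For the lower bound we use $L_1$ duality as in \cite{DKPZ21}. For each $f\in\cF$, the Hahn--Banach theorem gives $g$ with $|g|\le1$ that is orthogonal to all polynomials of degree at most $k$ and has $\E[fg]=E_k(f)$. With $A=0$ and $B=I_K$ this is a $k$-flat instance, and
\begin{equation}\label{eq:dual}
\noise(f,g)=\frac{1-E_k(f)}2,\qquad\blind(g)=\frac12 .
\end{equation}
Choose $f$ with $E_k(f)\ge E_k-\eps$ and apply Proposition~\ref{prop:hard} with $\eps/2$. The last sentence of the corollary follows from the upper bound at degree $k$ and the lower bound at degree $k-1$, both with a small enough accuracy parameter.
\end{proof}

\section{Proper Learning of Halfspaces at the Optimal Exponent}\label{sec:half}

We need approximations of threshold functions that preserve the mean. Define
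\[
\delta_k(T):=\min\{\|f_T-p\|_1:\ \deg p\le k,\ \E p=\E f_T\},\qquad\delta_k:=\sup_T\delta_k(T).
\]

\begin{theorem}[Sharp $L_1$ approximation of thresholds]\label{thm:approx}
As $k\to\infty$, both $\delta_k$ and $E_k(\sign)$ equal $(1+o(1))\sqrt\pi/(2\sqrt k)$. Moreover, for large $k$ we have $\delta_k(T)\le2\tail(T)$ whenever $1\le T\le T_k:=\sqrt{1.2\ln k}$.
\end{theorem}

The proof is in Appendix~\ref{app:approx}. Let $\sigma_k(T)$ be the number $\E f_T/(1-\delta_k)$ clipped to $[-1,1]$. It is an odd, nonincreasing function of $T$. Monotonicity is what will make the learner proper.

\begin{lemma}[Thresholds against flat labels]\label{lem:fiber}
For large $k$, every $T\in\R$ and every $k$-flat $g:\R\to[-1,1]$,
\[
\E[f_Tg]-(1-\delta_k)\,\sigma_k(T)\,\E g\le\delta_k .
\]
\end{lemma}

\begin{proof}
By symmetry assume $T\ge0$. Put $m:=\E g$ and $q:=(1+m)/2$. Flatness gives
\begin{equation}\label{eq:cov}
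\E[f_Tg]-m\E f_T\le\delta_k(T),\qquad\text{where }\E f_T=2\tail(T)-1 .
\end{equation}
If $2\tail(T)\ge\delta_k$, there is no clipping and \eqref{eq:cov} proves the claim. Otherwise $\sigma_k(T)=-1$, and $T\ge1$ because $k$ is large. The claim then reads $\E[g\,\mathbf 1\{z>T\}]\le\delta_kq$.

If $T\le T_k$, then \eqref{eq:cov} and Theorem~\ref{thm:approx} give
\[
\E[g\,\mathbf 1\{z>T\}]\le\tfrac12\delta_k(T)+m\tail(T)\le2q\tail(T)\le\delta_kq .
\]
If $T>T_k$, take $j:=\lfloor T_k^2/2\rfloor\le k/2$. We use $g\le(1+g)/2$, flatness, and $(2j-1)!!\le\sqrt2\,(2j/e)^j$ to get
\[
\E[g\,\mathbf 1\{z>T\}]\le\E\Big[\frac{1+g}2\cdot\frac{z^{2j}}{T^{2j}}\Big]=q\,\frac{(2j-1)!!}{T^{2j}}\le\sqrt2\,e^{-j}q=O(k^{-0.6})\,q\le\delta_kq .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Run the loop of Algorithm~\ref{alg:main} with $K=\Gamma=1$, a large degree $k$ and accuracy $\eps'$. Then minimize the empirical error over an $\eps'$-cover of the halfspaces with normal in $V$, including the constants. The size of the cover does not depend on $d$. So the sample size is $\widetilde O(d^{k/2})$, and the output has error at most $e_0+O(\eps')$, where $e_0$ is the least error of a halfspace with normal in $V$. We claim that
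\begin{equation}\label{eq:proper}
(1-\delta_k)\,e_0\le\OPT+3\eps'.
\end{equation}

Take $f=\sign(\ip wx-t)$ with $t$ finite and $\err(f)\le\OPT+\eps'$. If $w\in V$ the claim is clear. Otherwise write $w=w_V+a\xi$, with $a>0$ and $\xi$ a unit vector in $V^\perp$. Then $f(x)=f_{T(x)}(\ip\xi x)$, where $T(x):=(t-\ip{w_V}x)/a$. The function $h(x):=\sigma_k(T(x))$ is nondecreasing in $\ip{w_V}x$, so $e_0\le\err(h)$.

Let $G$ come from Theorem~\ref{thm:struct} with $W=\mathrm{span}(\xi)$. Apply Lemma~\ref{lem:fiber} for each value of $x_V$ and average. This gives $\E[fG]-(1-\delta_k)\E[hG]\le\delta_k$. Replacing $G$ by $y$ costs at most $4\eps'$. Hence $(1-\delta_k)\err(h)\le\err(f)+2\eps'$, and \eqref{eq:proper} follows.

One of the two constant classifiers has error at most $1/2$, so \eqref{eq:proper} also yields $e_0\le\OPT+\delta_k/2+3\eps'$. For (a), take the least $k$ with $\delta_k<2\eps$. By Theorem~\ref{thm:approx}, $k=(1+o(1))\pi/(16\eps^2)$. For (b), take the least $k$ with $1/(1-\delta_k)\le1+\mu$, so that $k=(1+o(1))\pi/(4\mu^2)$. In both cases choose $\eps'$ small enough. The exponent is $k/2$.

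For the lower bounds, apply Proposition~\ref{prop:hard} to the instance \eqref{eq:dual} with $f=\sign$. Guarantee (a) gives error below $1/2$ when $E_k(\sign)>2\eps$. Guarantee (b) does so when $E_k(\sign)>(\mu+2\eps)/(1+\mu)$. The largest such $k$ are $(1+o(1))\pi/(16\eps^2)$ and $(1+o(1))\pi/(4\mu^2)$, respectively.
\end{proof}

\section{Proper Learning of Halfspaces with Linearly Many Samples}\label{sec:linear}

In this section $\alpha:=\alpha_\star$, $x_\star:=\sqrt{2\ln2}$ and $u_\star:=\tail(x_\star)$. Thus $\varphi(x_\star)=\varphi(0)/2$ and $\alpha=1/(4u_\star)>2$. We first solve the moment problem for $k=1$ by an explicit dual certificate. We then use the certificate as the weight in a gradient method.

\subsection{An Optimal Linear Certificate}

The Gaussian isoperimetric function $I(u):=\varphi(\Phi^{-1}(u))$ is strictly increasing on $[0,1/2]$. It satisfies $I'=-\Phi^{-1}$ and $I''=-1/I$.

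\begin{lemma}\label{lem:iso}
If $u\ge u'\ge0$ and $\alpha(u+u')\le1/2$, then $I(u)+I(u')\le I\big((\alpha-1)u+(\alpha+1)u'\big)$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha(u+u')=1/2$. Then $u=u_\star+s/2$ and $u'=u_\star-s/2$ with $0\le s\le2u_\star$. The two sides of the inequality are
\[
J_1(s):=I(u_\star+s/2)+I(u_\star-s/2),\qquad J_2(s):=I(1/2-s).
\]
Both are bounded away from $0$, both equal $\varphi(0)$ at $s=0$, and both have derivative $0$ there. We have $J_2''=-1/J_2$. Since $1/a+1/b\ge4/(a+b)$, we also have $J_1''\le-1/J_1$. So $J:=J_2-J_1$ satisfies $J''\ge J/(J_1J_2)$. Integrating twice shows that its negative part obeys $J_-(s)\le C\int_0^sJ_-$. By Gr\"onwall's inequality, $J\ge0$.

Every other nonzero pair is $\lambda$ times a pair $(u,u')$ of this kind, with $0<\lambda<1$. For $v=\tail(x)$ and $x>0$,
\[
\frac{vI'(v)}{I(v)}=\frac{x\tail(x)}{\varphi(x)}=\int_0^\infty e^{-r-r^2/(2x^2)}\,dr,
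\]
which decreases as $v$ grows. Hence $I(\lambda v)/I(v)$ is nondecreasing on $(0,1/2]$. The number $v:=(\alpha-1)u+(\alpha+1)u'\le1/2$ is at least $u$ and $u'$. Therefore
\[
I(\lambda u)+I(\lambda u')\le\big(I(u)+I(u')\big)\,\frac{I(\lambda v)}{I(v)}\le I(\lambda v).\qedhere
\]
\end{proof}

\begin{theorem}[Linear certificate]\label{thm:cert}
There are a nonincreasing function $\sigma:\R\to[-1,1]$ and a function $b:\R\to(0,4]$ such that, for every $T$, the affine function $p_T(z):=\sigma(T)+b(T)z$ satisfies $\|\alpha f_T-p_T\|_1\le\alpha-1$.
\end{theorem}

\begin{proof}
We treat $T\ge0$ and extend by $\sigma(-T):=-\sigma(T)$ and $b(-T):=b(T)$. Let $\varrho_{\max}:=(\alpha+1)/(\alpha-1)$. For $\varrho\in[1,\varrho_{\max}]$, let $x_1>0$ and $x_2=\varrho x_1$ be the unique solution of
\begin{equation}\label{eq:nodes}
\varphi(x_1)+\varphi(x_2)=\varphi(T).
\end{equation}
Then $T<x_1\le x_2$ and $x_2\ge x_\star$. Put $u:=\tail(x_1)$, $u':=\tail(x_2)$ and $q(T,\varrho):=\tail(T)+u-u'$.

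As $\varrho$ grows, $x_1$ decreases and $x_2$ increases, so $q$ is strictly increasing in $\varrho$. Differentiating \eqref{eq:nodes} in $T$ gives
\[
0\le\partial_Tx_1=\frac{T\varphi(T)}{x_1\varphi(x_1)+\varrho x_2\varphi(x_2)},\qquad
\partial_Tq\le-\varphi(T)+\varrho\varphi(x_2)\,\partial_Tx_1\le-\varphi(T)+\frac{T\varphi(T)}{x_2}\le0 .
\]
Note that $q(T,1)=\tail(T)\le1/2$. Let $\varrho(T)$ be the largest $\varrho\in[1,\varrho_{\max}]$ with $q(T,\varrho)\le1/2$. It is nondecreasing in $T$, and $\varrho(0)=1$. At $\varrho=\varrho(T)$, define
\[
\sigma(T):=-\alpha\,\frac{\varrho-1}{\varrho+1},\qquad b(T):=\frac{2\alpha}{x_1+x_2}\le\frac{2\alpha}{x_\star}<4 .
\]
Then $\sigma$ is nonincreasing, $\sigma(0)=0$ and $\sigma\ge-1$. Either $q=1/2$, or $\varrho=\varrho_{\max}$ and $\sigma=-1$. In both cases $\sigma\cdot(2q-1)=1-2q$.

We have $p_T(-x_1)=-\alpha$ and $p_T(x_2)=\alpha$. So
\begin{equation}\label{eq:gT}
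g_T:=\sign(\alpha f_T-p_T)\quad\text{equals $+1$ on }(-\infty,-x_1)\cup(T,x_2)\text{ and $-1$ elsewhere.}
\end{equation}
Thus $\E g_T=2q-1$ and $\E[f_Tg_T]=1-2(u+u')$, and \eqref{eq:nodes} gives $\E[zg_T]=0$. It follows that
\[
\|\alpha f_T-p_T\|_1=\E[(\alpha f_T-p_T)g_T]=\alpha-1-2\big(\alpha(u+u')-q\big).
\]
Suppose that $\alpha(u+u')<q$. Since $q\le1/2$, Lemma~\ref{lem:iso} applies. The number $v:=\alpha(u+u')-(u-u')$ is less than $\tail(T)\le1/2$. So \eqref{eq:nodes} gives $I(\tail(T))=I(u)+I(u')\le I(v)<I(\tail(T))$, a contradiction. Hence $\alpha(u+u')\ge q$, which completes the proof.
\end{proof}

\subsection{Gradient Descent with the Certificate}

For a unit vector $w$, let $\err(w)$ be the least error of a halfspace with normal $w$. For $\theta\in(0,\pi/2]$ and $t\in\R$, define
\[
G(w,\theta,t):=\E\Big[y\;b\Big(\frac{t-\ip wx\cos\theta}{\sin\theta}\Big)\,\big(x-\ip wxw\big)\Big].
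\]
This vector is orthogonal to $w$ and has norm at most $4$. If $w$ misses the target error, then $G$ points toward a better normal.

\begin{lemma}[Correlation with the missing direction]\label{lem:step}
Let $\xi\perp w$ be a unit vector and $f(x):=\sign(\ip{w\cos\theta+\xi\sin\theta}x-t)$. Then
\[
\ip{G(w,\theta,t)}\xi\ge2\big(\err(w)-\alpha\,\err(f)\big).
\]
\end{lemma}

\begin{proof}
Put $T:=(t-\ip wx\cos\theta)/\sin\theta$ and $z:=\ip\xi x$. These are independent, and $f(x)=f_T(z)$. Theorem~\ref{thm:cert} gives $\E[y(\alpha f-\sigma(T)-b(T)z)]\le\alpha-1$. This rearranges to $\ip G\xi\ge2(\err(\sigma(T))-\alpha\,\err(f))$. Since $\sigma(T)$ is nondecreasing in $\ip wx$, its error is at least $\err(w)$.
\end{proof}

The angle $\theta$ to the best normal is unknown, so we follow a decreasing schedule of upper bounds for it and try all thresholds on a grid. This outer structure follows \cite{ABL17,DKTZ22}; the weight $b$ is what gives the optimal factor. In Algorithm~\ref{alg:linear}, $\widehat G$ is the empirical version of $G$. The operation $\mathrm{round}$ scales a vector to unit length, rounds its coordinates to multiples of $\Delta/(2\sqrt d)$, and scales it to unit length again. It changes the direction by at most $\Delta$. By a volume bound it takes at most $(C/\Delta)^d$ values.

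The function $b$ is fixed and is determined by monotone scalar equations. We charge unit cost for evaluating $b$ and $\Phi^{-1}$. An error of $\eps/10$ in each value of $b$ would not affect the proof.

\begin{algorithm}[h]
\caption{Proper Learner for Halfspaces with Factor $\alpha_\star$}\label{alg:linear}
\begin{algorithmic}[1]
\State \textbf{Input:} $\eps,\delta$ and $n$ samples from $D$
\State Set $\zeta\gets\eps^2/100$, $\Delta\gets\zeta\eps/2$, $\theta_i\gets\pi/2-i\Delta$ and $N\gets\lceil1/\eps\rceil$
\For{$t\in\{\Phi^{-1}(j/N):0<j<N\}$ and $w_0\in\{e_1,-e_1\}$}
\For{$i=0,1,\dots$ while $\theta_i>\eps$}
\State $w_{i+1}\gets\mathrm{round}\big(w_i+\zeta\,\widehat G(w_i,\theta_i,t)\big)$
\EndFor
\EndFor
\State \Return a halfspace of least empirical error whose normal is one of the computed $w_i$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
\emph{Sampling.} The vector inside the expectation that defines $G$ is subgaussian with constant norm in every direction. For fixed $(w,\theta,t)$, a net of the sphere therefore gives $\Pr[\|\widehat G-G\|>\eps]\le2\cdot5^de^{-\Omega(n\eps^2)}$. The algorithm can only meet $(1/\eps)^{O(d)}$ triples. So, with the stated $n$ and probability $1-\delta$, we have $\|\widehat G-G\|\le\eps$ for all of them. By the VC inequality we may also assume that all halfspaces have empirical error within $\eps/2$ of their true error. There are $O(\eps^{-4})$ iterates, and each costs $O(n(d+\log n))$ including the search for its best threshold.

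\emph{Progress.} There is a halfspace $f^*=\sign(\ip{w^*}x-t)$ with $t$ on the grid and $\err(f^*)\le\OPT+2\eps$. Consider the run with this $t$ and with $\ip{w_0}{w^*}\ge0$. Suppose that all its iterates satisfy
\begin{equation}\label{eq:bad}
\err(w_i)>\alpha\,\err(f^*)+2\eps .
\end{equation}
We show by induction that the angle $\vartheta_i$ between $w_i$ and $w^*$ is at most $\theta_i$. This holds for $i=0$. Write $\widehat G:=\widehat G(w_i,\theta_i,t)$, and note that $\widehat G\perp w_i$ and $\|\widehat G\|\le5$.

If $\vartheta_i\le\theta_i-\eps/2$, then $\vartheta_{i+1}\le\vartheta_i+5\zeta+\Delta\le\theta_{i+1}$.

Otherwise $\theta_i-\eps/2<\vartheta_i\le\theta_i$, so $\vartheta_i>\eps/2$ and $\sin\vartheta_i\ge\eps/\pi$. Write $w^*=w_i\cos\vartheta_i+\xi\sin\vartheta_i$ with $\xi\perp w_i$ a unit vector. The halfspace with normal $w_i\cos\theta_i+\xi\sin\theta_i$ and threshold $t$ has error at most $\err(f^*)+\eps/(2\pi)$. Lemma~\ref{lem:step} and \eqref{eq:bad} give $\ip G\xi\ge(4-\alpha/\pi)\eps>3.3\,\eps$, and so $\ip{\widehat G}\xi\ge2\eps$. The angle $\vartheta'$ between $w_i+\zeta\widehat G$ and $w^*$ then satisfies
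\[
\cos\vartheta'\ge\frac{\cos\vartheta_i+2\zeta\eps\sin\vartheta_i}{\sqrt{1+25\zeta^2}}
\ge\cos\vartheta_i+2\zeta\eps\sin\vartheta_i-25\zeta^2
\ge\cos\vartheta_i+\zeta\eps\sin\vartheta_i\ge\cos(\vartheta_i-\zeta\eps).
\]
Hence $\vartheta_{i+1}\le\vartheta_i-\zeta\eps+\Delta\le\theta_{i+1}$, which completes the induction.

The last iterate is thus within angle $\eps$ of $w^*$, and this contradicts \eqref{eq:bad}. So some iterate violates \eqref{eq:bad}, and the output has error at most $\alpha\,\OPT+8\eps$. Rescaling $\eps$ proves the first claim.

\emph{Hardness below exponent $3/2$.} Let $g(z):=\sign(z)$ for $|z|<x_\star$ and $g(z):=-\sign(z)$ otherwise. This function is odd, and $\E[zg]=2\varphi(0)-4\varphi(x_\star)=0$. So it is $2$-flat. We have $\blind(g)=1/2$ and $\noise(\sign,g)=2u_\star=1/(2\alpha_\star)$. Proposition~\ref{prop:hard} with $k=2$ proves the second claim.

\emph{A better factor at exponent $3/2$.} For $3$-flat $g:\R\to[-1,1]$ and $T\in\R$, Theorem~\ref{thm:cert} gives
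\begin{equation}\label{eq:tight}
\alpha\E[f_Tg]-|\E g|\le\E[(\alpha f_T-p_T)g]\le\|\alpha f_T-p_T\|_1\le\alpha-1 .
\end{equation}
Equivalently, $\blind(g)\le\alpha\,\noise(f_T,g)$. Let $\alpha_3\le\alpha$ be the supremum of $1$ and of all these ratios $\blind(g)/\noise(f_T,g)$. Conditioning a flat instance on $s$ leaves a threshold function of $\pm z$ or a constant, so $\Psi_3(\beta)\le\alpha_3\beta$. By Theorem~\ref{thm:main}(a), it suffices to prove $\alpha_3<\alpha$.

Suppose instead that the ratios of some pairs $(T_n,g_n)$ tend to $\alpha$. By symmetry take $T_n\ge0$. For a $3$-flat $g$ with $q:=(1+\E g)/2>0$, the density $(1+g)\varphi/(2q)$ has mean $0$ and variance $1$. If $T\ge1$, Cantelli's inequality gives $\noise(f_T,g)\ge q/2\ge\blind(g)/2$. Since $\alpha>2$, we have $T_n<1$ for large $n$. Pass to a subsequence along which $T_n\to T$ and $g_n\to g$ weak-$*$ in $L_\infty$. The limit $g$ is $3$-flat and gives equality throughout \eqref{eq:tight}. Thus $g$ is the function $g_T$ of \eqref{eq:gT} almost everywhere. But then $(g-\E g)(z+x_1)(z-T)(z-x_2)$ is negative almost everywhere, which contradicts $3$-flatness.
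\end{proof}

\appendix

\section{Estimating the Influence Matrix}\label{app:gram}

We use the following matrix moment inequality.

\begin{fact}[{\cite[Theorem~I]{Tro16}}]\label{fact:tropp}
Let $S_1,\dots,S_n$ be independent centered $d_1\times d_2$ random matrices with sum $S$, and let $\Lambda:=4(1+2\lceil\log(d_1+d_2)\rceil)$. Then
\[
(\E\|S\|^2)^{1/2}\le\sqrt{\Lambda\max\{\|\E SS^\top\|,\|\E S^\top S\|\}}+\Lambda\big(\E\max_i\|S_i\|^2\big)^{1/2}.
\]
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:gram}]
Write $Z:=Z_j(x)$, and let $\lesssim$ hide factors $C_j(\log2n)^{C_j}$. By Fact~\ref{fact:gauss}(i), $\E(u^\top Zv)^2\le\|u\|^2\|v\|^2$ for all vectors $u,v$. Also $\|A\|_F^2=\E[\omega\ip AZ]\le\|A\|_F$, so $\|A\|_F\le1$.

Let $B$ be a fixed matrix with $d^{j-1}$ columns and at most $d^j$ rows. For unit vectors $u,u'$, summing over coordinates gives
\[
\E\|BZ^\top u\|^2\le\|B\|_F^2,\qquad\E\|ZB^\top u'\|^2\le d\|B\|^2,\qquad\E\|ZB^\top\|_F^2\le d\|B\|_F^2 .
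\]
The function $\|ZB^\top\|_F^2$ is a nonnegative polynomial of degree at most $2j$. By Fact~\ref{fact:gauss}(iii) with $q=2+\log n$, the expected maximum of $n$ copies of it is $\lesssim d\|B\|_F^2$. Apply Fact~\ref{fact:tropp} to $S_i=(\omega_iZ_j(x_i)-A)B^\top/n$. Centering only lowers the two second-moment matrices, and $n\ge d$. We obtain
\begin{equation}\label{eq:onesided}
\E\big\|(\widehat A_1-A)B^\top\big\|^2\lesssim\frac{\|B\|_F^2+d\|B\|^2}n+\frac{d\|B\|_F^2}{n^2}\lesssim\frac{\|B\|_F^2+d\|B\|^2}n ,
\end{equation}
and the same bound for $\widehat A_2$.

We use \eqref{eq:onesided} three times. With $B$ the identity, it gives $\E\|\widehat A_2\|^2\lesssim1+d^{j-1}/n$. A direct computation gives $\E\|\widehat A_2\|_F^2\le1+d^j/n$. Conditioning on the second sample and taking $B=\widehat A_2$ therefore gives
\[
\E\big\|(\widehat A_1-A)\widehat A_2^\top\big\|^2\lesssim\frac dn+\frac{d^j}{n^2}.
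\]
Finally, $B=A$ gives $\E\|(\widehat A_2-A)A^\top\|^2\lesssim d/n$. The proposition follows from
\[
\widehat A_1\widehat A_2^\top-AA^\top=(\widehat A_1-A)\widehat A_2^\top+A(\widehat A_2-A)^\top .\qedhere
\]
\end{proof}

\section{Sharp Approximation of Thresholds}\label{app:approx}

Here we prove Theorem~\ref{thm:approx}. Since $E_k(\sign)\le\delta_k$, it suffices to bound $\delta_k(T)$ from above and $E_k(\sign)$ from below. Fix $\kappa\in(0,1/2)$. We let $k\to\infty$ first and then $\kappa\to0$.

\paragraph{Upper bound.}
As in \cite{DKN10}, we pass through a band-limited function. We use the classical extremal one (see \cite{Vaa85}),
\[
S(x):=\frac1\pi\int_0^\pi\cot(\omega/2)\sin(\omega x)\,d\omega,\qquad r(x):=\sign(x)-S(x).
\]
For $x>0$, integrate $\cot(\omega/2)e^{i\omega x}$ around the half-strip $0\le\operatorname{Re}\omega\le\pi$, $\operatorname{Im}\omega\ge0$, indented at $0$. Taking imaginary parts gives
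\[
r(x)=\frac{\sin\pi x}\pi\int_0^\infty e^{-xu}\tanh(u/2)\,du .
\]
Thus $r$ is odd and $|r(x)|\le1/x^2$. Since $\int_0^\infty|\sin\pi x|e^{-xu}dx=\pi\coth(u/2)/(\pi^2+u^2)$, we also get $\int_\R|r|=1$.

Put $\Omega:=(1-\kappa)\sqrt{2k}$ and $S_T(z):=S(\Omega(z-T)/\pi)$. Then
\begin{equation}\label{eq:band}
\|f_T-S_T\|_1=\frac\pi\Omega\int|r(x)|\,\varphi\Big(T+\frac{\pi x}\Omega\Big)dx\le\frac{\pi\varphi(0)}\Omega=\frac{\sqrt\pi}{2(1-\kappa)\sqrt k}.
\end{equation}
Because $r$ is odd and $\varphi$ is bounded and Lipschitz, dominated convergence gives, uniformly in $T$,
\[
\E[f_T-S_T]=\frac\pi\Omega\int r(x)\Big(\varphi\Big(T+\frac{\pi x}\Omega\Big)-\varphi(T)\Big)dx=o(1/\Omega).
\]
For $1\le T\le T_k$, split the integral in \eqref{eq:band} at $|x|=\Omega/(\pi T)$. On the inner part the density is at most $e\,\varphi(T)$, and on the outer part $|r|$ has integral $O(T/\Omega)$. Hence
\begin{equation}\label{eq:bandtail}
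\|f_T-S_T\|_1=O\big(\varphi(T)/\Omega+T/\Omega^2\big)=o(\tail(T)),
\end{equation}
uniformly in this range, because $\tail(T)\ge\varphi(T)/(2T)$ and $\varphi(T)\ge k^{-0.6}/\sqrt{2\pi}$.

We now replace $S_T$ by a polynomial. To get the sharp constant we truncate the Hermite expansion for the narrower Gaussian $\cN(0,v)$, with $v:=1/(2(1-\kappa))$. Under this measure, the degree-$j$ part of $e^{i\lambda z}$ has squared norm $\Pr[\Pois(v\lambda^2)=j]$. Note that $v\Omega^2=(1-\kappa)k$. For $0\le\lambda\le\Omega$, the squared truncation error at degree $k$ is therefore
\[
\Pr[\Pois(v\lambda^2)>k]\le v\lambda^2\Pr[\Pois((1-\kappa)k)\ge k]\le v\lambda^2e^{-\kappa^2k/2}.
\]
Since $v>1/2$, the Cauchy--Schwarz inequality bounds the $L_1(\cN(0,1))$ norm of any function by $C_\kappa$ times its $L_2(\cN(0,v))$ norm. Truncate each $\sin(\lambda(z-T))$, with $\lambda=\omega\Omega/\pi$, inside the integral that defines $S_T$, and use $\omega\cot(\omega/2)\le2$. This gives a polynomial $p$ of degree at most $k$ with $\|S_T-p\|_1=O_\kappa(\Omega e^{-\kappa^2k/4})$, uniformly in $T$.

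Adding a constant to $p$ shows that $\delta_k(T)\le\|f_T-p\|_1+|\E[f_T-p]|$. Both upper bounds in Theorem~\ref{thm:approx} now follow from \eqref{eq:band} and \eqref{eq:bandtail}.

\paragraph{Lower bound.}
Now put $\Omega:=(1+\kappa)\sqrt{2k}$ and
\[
g(z):=\sign(\sin\Omega z)=\frac4\pi\sum_{l\text{ odd}}\frac{\sin(l\Omega z)}l .
\]
Let $p$ attain $E_k(\sign)$. Then $\|p\|_1\le2$ and $E_k(\sign)\ge\E[g\cdot\sign]-|\E[gp]|$.

The function $\int_0^zg$ is a triangle wave of period $2\pi/\Omega$ and mean $\pi/(2\Omega)$. Integration by parts and averaging over periods give
\[
\E[g\cdot\sign]=2\int_0^\infty\Big(\int_0^zg\Big)z\varphi(z)\,dz=(1+o(1))\frac{\pi\varphi(0)}\Omega=\frac{(1+o(1))\sqrt\pi}{2(1+\kappa)\sqrt k}.
\]

It remains to show that $\E[gp]$ is exponentially small in $k$. Let $\psi_j$ be the Hermite functions, which form the orthonormal basis of $L_2(\R)$ obtained from the functions $z^je^{-z^2/2}$. We use three classical properties: $|\psi_j|\le1$; $|\int\psi_j(z)e^{i\lambda z}dz|=\sqrt{2\pi}\,|\psi_j(\lambda)|$; and Mehler's formula
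\[
\sum_je^{-2tj}\psi_j(\lambda)^2=\big(\pi(1-e^{-4t})\big)^{-1/2}e^{-\lambda^2\tanh t}\qquad(t>0).
\]
Write $p\varphi=\sum_{j\le k}c_j\psi_j$. Then $|c_j|\le\|p\|_1\le2$. Fix $t>0$ with $t\le(1+\kappa)\tanh t$. For $j\le k$ and $\lambda\ge\Omega$ we have $2tj\le\lambda^2\tanh t/(1+\kappa)$, so
\[
\psi_j(\lambda)^2\le C_\kappa\exp\Big(-\frac{\kappa\tanh t}{1+\kappa}\,\lambda^2\Big).
\]
Thus $|\E[p\sin(\lambda z)]|\le C_\kappa'\,k\,e^{-c_\kappa\lambda^2}$ for all $\lambda\ge\Omega$, with $c_\kappa>0$. The partial sums of the Fourier series of $g$ are uniformly bounded, so we may integrate term by term. Summing over $\lambda=l\Omega$ gives $|\E[gp]|=O_\kappa(ke^{-c_\kappa k})$, which completes the proof. \qed

\end{document}
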